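\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[F-purity and F-regularity in rings of invariants]
{A criterion for F-purity and F-regularity in rings of invariants of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $K$ be a perfect field of characteristic $p>0$, let $V=K^n$, and let $G$ be
a finite subgroup of $GL(V)$, acting on $R=K[V]=K[X_1,\dots,X_n]$. If $p$ does
not divide $|G|$, averaging over the group shows that the ring of invariants
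$R^G$ is F--regular. In the modular case there is a wider range of behavior.
D.~Glassbrenner showed that $R^G$ is F--pure whenever $G$ permutes the
variables, \cite{Gl}. A.~K.~Singh showed that for the alternating group and $p$
odd it is F--regular only in the nonmodular case, and that it is not even
F--pure for $Sp_4(\F_q)$, or for $Sp_{2m}(\F_q)$ with $m\ge2$ and $q\ge 4m-4$,
\cite{Singh}. By work of A.~Broer and T.~Yasuda, a modular group without
pseudo-reflections never has F--regular invariants, \cite{Br05, Yasuda}.
Recently Y.~Chen proved the conjecture of Shank and Wehlau, \cite{SW}, in the
form given to it by Broer: the invariants of a $p$--group are F--regular only if
they form a polynomial ring, \cite[Theorem 1.3]{Chen}.

\medskip

We shall give necessary and sufficient conditions, valid for every finite group,
for $R^G$ to be F--pure and for it to be F--regular. They compare two integers
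attached to each {\it isotropy subgroup}\/ $H$ of $G$, by which we mean the
pointwise stabilizer of a subspace of $V$. The first is the degree $\delta(H)$
of the different of $R$ over $R^H$. It is a weighted count of the reflecting
hyperplanes of $H$, and is zero if there are none. For the second, restrict the
invariants of $H$ to the fixed space $V^H$. The restrictions always form a
polynomial ring on powers of linear forms, and $\sigma(H)$ is the sum of the
degrees of its generators. Our main result, Theorem \ref{T:main}, says that
{\it $R^G$ is F--pure if and only if
$$
\sigma(H)\le n+\delta(H)
$$
for every isotropy subgroup $H$, and is F--regular if and only if the inequality
is strict whenever $H\ne 1$.} There is no hypothesis on $p$, on the
representation, or on the depth of $R^G$, and one does not need to know
generators or relations for $R^G$.

\medskip

It follows that for subgroups of $SL(V)$ with $p>n$, F--purity already implies
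F--regularity. The method also gives a converse to Glassbrenner's theorem: if
$G$ has no pseudo-reflections, then $R^G$ is F--pure precisely when a Sylow
$p$--subgroup permutes a basis of $V$. The theorems of \cite{Singh} become short
computations of $\sigma$. The criterion also finds F--pure rings of a different
kind. In characteristic two, six general points of the projective plane
determine a group generated by transvections whose invariants are F--pure but
not F--regular, so that such groups occur in continuous families.

\medskip

The necessity of the inequalities comes from the translations of $V$ along
$V^H$. For sufficiency we specialize to a finite field, and write the Frobenius
trace as a sum over the rational points of $V$. Each orbit contributes a
transfer from its stabilizer. Consequently either $R^G$ is a direct summand of
the invariants of a smaller isotropy subgroup, or the sum is decided by the
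fixed points alone. The link between Frobenius splittings and sums over rational
points is that of the Chevalley--Warning theorem, and has been used by
A.~Knutson, \cite{Knutson}. Transfers twisted by the different were studied by
Broer, \cite{Br05}. The largest of the degrees which make up $\sigma(H)$ is the
degree of reductivity of \cite{EK, KS}, and translations along fixed vectors
were applied to coinvariants in \cite{ES}.

\medskip

The last section concerns $p$--groups. We prove that for $p\ge5$ the invariants
of a $p$--group form a polynomial ring as soon as they are Cohen--Macaulay and
F--pure. Since F--regular rings of invariants have both properties, this
strengthens Chen's theorem in these characteristics, and the proof builds on his
induction along a flag. The statement is false for $p=2$ and $p=3$.

\section{Frobenius splittings and retractions}

We refer to \cite{HHjams, HHjalg} for tight closure, and record only what is
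needed below. The letter $q$ denotes a power of $p$ with $q>1$.

\medskip

Let $A\subseteq B$ be a module--finite extension of graded domains. The elements
$\rho(1)$, for $\rho\in\Hom_A(B,A)$, form a homogeneous ideal $J(A,B)$ of $A$.
It contains the image of every $A$--linear map $B\to A$, and it is the unit
ideal if and only if $A$ is a direct summand of $B$. Direct summands of regular
rings are F--regular, and an F--regular ring splits from its module--finite
extensions, \cite[Theorem 5.25]{HHjalg}. Hence $R^G$ is {\it F--regular}\/ if
and only if it is a direct summand of $R$.

\medskip

A ring is {\it F--pure}\/ if its Frobenius endomorphism is pure. An additive map
$\phi$ is {\it $q^{-1}$--linear}\/ if $\phi(f^qg)=f\phi(g)$. For any fixed $q$,
the ring $R^G$ is F--pure if and only if some $q^{-1}$--linear map $R^G\to R^G$
takes the value $1$. A subring which is a direct summand of an F--pure ring is
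F--pure.

\medskip

Neither property of $R^G$ is affected by extending $K$. This is clear for the
existence of a retraction, and for F--purity it follows from Fedder's criterion,
\cite{Fedder}. Thus nothing is lost by our assumption that $K$ is perfect.

\medskip

We write $\kappa$ for the $q^{-1}$--linear map on $R$, and on its fraction field
$L$, which sends $(X_1\dotsm X_n)^{q-1}$ to $1$ and kills the other monomials
with all exponents less than $q$. The {\it Hasse derivatives}\/
$\partial_i^{(j)}$ are defined by
$f(X_1,\dots,X_i+t,\dots,X_n)=\sum_j t^j\partial_i^{(j)}f$. Lucas' theorem,
applied to monomials, gives
\begin{equation}\label{E:hasse}
\kappa\,\partial_i^{(j)}=\partial_i^{(j/q)}\kappa \quad\text{if } q\mid j,
\qquad\qquad \kappa\,\partial_i^{(j)}=0\quad\text{if } q\nmid j .
\end{equation}

\section{Fixed spaces and the different}

In this section we define $\sigma$ and $\delta$ and collect some standard facts.
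The first is contained in \cite{Kemper, Br10}.

\begin{lem}\label{L:isotropy}
For $a\in V$, the completion of $R^G$ at the image of $a$ is isomorphic to the
completion of $R^{G_a}$ at its homogeneous maximal ideal. If $R^G$ is F--pure,
F--regular, or Cohen--Macaulay, then so is $R^H$ for every isotropy subgroup $H$.
\end{lem}

\begin{proof}
Completing $R$ at the image of $a$ gives $\prod_{b\in Ga}\widehat R_b$, whose
ring of invariants is $(\widehat R_a)^{G_a}$. If the latter splits from the
product then, being local, it splits from one factor, and so from
$\widehat R_a$. Translation by $a$ commutes with $G_a$, and identifies
$\widehat R_a$ with $\widehat R_0$. The three properties of the graded ring
$R^{G_a}$ can be tested on its completion at the origin. For a general isotropy
subgroup, repeat this with the vectors in a basis of the subspace.
\end{proof}

The next lemma is the familiar description of the invariants of a homogeneous
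additive group scheme, compare \cite{Hironaka}.

\begin{lem}\label{L:additive}
Let $C$ be a graded subalgebra of $K[Y_1,\dots,Y_s]$, over which this ring is
module--finite, and suppose that $C$ is stable under all Hasse derivatives.
After a linear change of variables, $C=K[Y_1^{d_1},\dots,Y_s^{d_s}]$, where the
$d_i$ are powers of $p$.
\end{lem}

\begin{proof}
We may assume that $Y_1,\dots,Y_r$ is a basis for the linear forms in $C$. For
$i\le r$ and $f\in C$ we have
$f|_{Y_i=0}=\sum_j(-Y_i)^j\partial_i^{(j)}f\in C$. Applying this to the
derivatives of $f$ shows that $C=C'[Y_1,\dots,Y_r]$, where
$C'=C\cap K[Y_{r+1},\dots,Y_s]$ contains no nonzero linear form. If a form
$f\in C'$ involved a monomial $Y^\alpha Y_i$ whose exponent in $Y_i$ is prime to
$p$, then $\partial^{(\alpha)}f$ would be a nonzero linear form in $C'$. So
$C'\subseteq K[Y_{r+1}^p,\dots,Y_s^p]$. Repeat the argument with these $p$th
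powers as variables, using that $K$ is perfect. The process ends because the
extension is module--finite.
\end{proof}

Translations along $Z=V^G$ commute with $G$, so the lemma applies to the image
of the restriction map $R^G\to K[Z]$. We may therefore choose the coordinates,
and homogeneous invariants $N_1,\dots,N_s$, in such a way that $Z$ is defined by
$X_{s+1}=\dots=X_n=0$ and
\begin{equation}\label{E:N}
R^G|_Z=K[X_1^{d_1},\dots,X_s^{d_s}],\qquad N_i|_Z=X_i^{d_i}.
\end{equation}
We set
$$
\sigma(G)=d_1+\dots+d_s .
$$
For example $\sigma(1)=n$, and $\sigma(G)=\dim V^G$ in the nonmodular case. By
\cite{EK} no $d_i$ exceeds the order of a Sylow $p$--subgroup, so $\sigma(G)$
can be read off from the invariants of $p$--power degree up to that order.

\medskip

For $H\le G$ let $\Tr_H^G:L^H\to L^G$ be the trace. The set of $u\in L$ with
$\Tr_1^G(uR)\subseteq R^G$ is a divisorial ideal, so it equals $\theta_G^{-1}R$
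for a form $\theta_G$, the {\it different}, which is invariant up to scalars. We
set $\delta(G)=\deg\theta_G$. The following facts are obtained by localizing at
primes of height one; see \cite[Chapter 3]{Benson} and \cite{Br05}. First,
$\theta_G=\prod_U\theta_{G_U}$, where $U$ runs over the hyperplanes with
nontrivial pointwise stabilizer $G_U$, and $\theta_{G_U}$ is a power of a linear
form $x_U$ defining $U$. In particular $\theta_G$ is unchanged by translations
along $V^G$. Second, by transitivity of the different, $\theta_H$ divides
$\theta_G$, and
\begin{equation}\label{E:trace}
\Tr_H^G(uR^H)\subseteq R^G\qquad\text{whenever } u\in L^H \text{ and }
u\,\theta_G/\theta_H\in R .
\end{equation}
Third, over the smooth locus of $R^G$ the different is the Jacobian ideal.

\medskip

Let $m_U$ be the order of $\det(G_U)$. A semi-invariant of $G_U$ which does not
vanish on $U$ is invariant, so the kernel of $R^{G_U}\to K[U]$ is generated by
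$x_U^{m_U}$. By \eqref{E:N}, $R^{G_U}$ is then a polynomial ring whose degrees
add up to $m_U+\sigma(G_U)$. Taking the Jacobian, we get
\begin{equation}\label{E:delta}
\delta(G)=\sum_U\bigl(m_U+\sigma(G_U)-n\bigr).
\end{equation}
Here $\sigma(G_U)$ is a sum of $n-1$ powers of $p$. Consequently
\begin{equation}\label{E:cong}
\delta(G)\equiv0\pmod{p-1}\qquad\text{if } G\le SL(V).
\end{equation}

\medskip

Write $\theta=\theta_G$. The group acts on the form
$\omega=\theta\,dX_1\wedge\dots\wedge dX_n$ through a character $\chi$. We call
$q$ {\it admissible}\/ if $\chi^{q-1}=1$. There are arbitrarily large admissible
$q$, and if $K=\F_q$ then $q$ is admissible. The following is a case of the
usual relation between Frobenius splittings and ramification, see \cite{ST}.

\begin{lem}\label{L:cartier}
Let $q$ be admissible, and put $\Phi(f)=\kappa(\theta f)/\theta$. Then $\Phi$
maps $R^G$ to itself, and the $q^{-1}$--linear maps $R^G\to R^G$ are the maps
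$f\mapsto\Phi(hf)$ with $h\in R^G$. In particular $R^G$ is F--pure if and only
if $\kappa(\theta h)\neq0$ for some invariant form $h$ of degree
$(q-1)(n+\delta(G))$.
\end{lem}

\begin{proof}
The iterated Cartier operator on rational $n$--forms is
$\mathcal C(f\,dX)=\kappa(f)\,dX$. It does not depend on coordinates, and is
compatible with the separable extension $L^G\subse L$. We have
$\Phi(f)=\mathcal C(f\omega)/\omega$. At a prime $\mathfrak q$ of height one
$R^G$ is smooth. If $\omega'$ generates its $n$--forms there, then
$f\mapsto\mathcal C(f\omega')/\omega'$ generates the $q^{-1}$--linear maps of
$(R^G)_{\mathfrak q}$, \cite[\S1.3]{BK}. Since the Jacobian ideal is the
different, $\omega'=u\omega$ for a unit $u$ of $R_{\mathfrak q}$. So this
generator is $f\mapsto\Phi(u^{1-q}f)$, and $u^{1-q}$ is an invariant unit. Thus
$\Phi$ is a generator at every such prime, and the first assertion follows as
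$R^G$ is normal. For the last, note that $\Phi$ takes forms of degree $d$ to
forms of degree $\bigl(d-(q-1)(n+\delta(G))\bigr)/q$.
\end{proof}

\begin{lem}\label{L:special}
There is a faithful $n$--dimensional representation $V'$ of $G$ over a finite
field which has the same isotropy subgroups as $V$ and the same values of
$\sigma$ and $\delta$ on all subgroups. It may be chosen so that each of the
following holds for $V'$ if and only if it holds for $V$: the invariants are
F--pure; the invariants are F--regular; a given subgroup permutes a basis.
\end{lem}

\begin{proof}
Let $D\subseteq K$ be a finitely generated subring over which $G$ and the forms
$x_U$ are defined. We shall invert finitely many nonzero elements of $D$ and
reduce modulo a maximal ideal. By generic freeness we can arrange that, for each
subgroup $H$, the formation of $(D^n)^H$, of $D[X]^H$, and of the image of the
restriction of $D[X]^H$ to $(D^n)^H$ commutes with reduction. We also arrange
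that no $x_U$ reduces to zero. The dimensions of the fixed spaces determine the
kernel and the isotropy subgroups, and the Hilbert series of the restricted
invariants determines $\sigma(H)$. Orders of roots of unity are preserved. By
\eqref{E:delta} the numbers $\delta(H)$ are preserved, and $\theta$ reduces to
the different of $V'$.

\medskip

Fix an admissible $q$. F--purity is the nonvanishing of the linear map
$h\mapsto\kappa(\theta h)^q$ on invariants of degree $(q-1)(n+\delta(G))$.
F--regularity is the nonvanishing of $f\mapsto\theta\Tr_1^G(f/\theta)$ on forms
of degree $\delta(G)$. A subgroup $P$ has finitely many permutation modules $M$
of dimension $n$, and by the Noether--Deuring theorem $M\cong V$ if and only if
the determinant is a nonzero polynomial on $\Hom_P(M,V)$. After a further
localization, each of these maps and polynomials is defined over $D$, commutes
with reduction, and reduces to zero only if it is zero.
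\end{proof}

\section{Rings of invariants which are F--pure or F--regular}

Throughout this section $A=R^G$, with homogeneous maximal ideal $\m$. We write
$Z$, $\theta$, $\delta$, $\sigma$ for $V^G$, $\theta_G$, $\delta(G)$,
$\sigma(G)$, and use the coordinates of \eqref{E:N}. Let $\p$ be the kernel of
$A\to K[Z]$, and let
$$
h_q=(N_1\dotsm N_s)^{q-1},
$$
an invariant of degree $(q-1)\sigma$.

\begin{lem}\label{L:necessary}
If $A$ is F--pure then $\sigma\le n+\delta$. If $A$ is F--regular and $G\ne1$,
then $\sigma<n+\delta$.
\end{lem}

\begin{proof}
Let $q$ be admissible, and let $\lambda(f)$ be the constant term of $\Phi(f)$,
for $f\in A$. The map $\lambda$ vanishes in every degree other than
$(q-1)(n+\delta)$. So
$$
I=\{f\in A:\lambda(fA)=0\}
$$
is a homogeneous ideal which contains all invariant forms of degree greater than
$(q-1)(n+\delta)$. As $A$ is F--pure, $I\subseteq\m$.

\medskip

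Let $i\le s$. The operators $\partial_i^{(j)}$ preserve $A$ and commute with
multiplication by $\theta$. If $0<l<d_i$, then by \eqref{E:N} no invariant
involves the monomial $X_i^l$, so $\partial_i^{(l)}A\subseteq\m$. Using
\eqref{E:hasse} we obtain
$$
\lambda(\partial_i^{(j)}A)=0\qquad\text{for } 0<j<qd_i .
$$
For such $j$, and for $f\in I$ and $g\in A$, the Leibniz rule gives
$$
0=\lambda\bigl(g\,\partial_i^{(j)}f\bigr)+
\sum_{l<j}\lambda\bigl(\partial_i^{(l)}f\cdot\partial_i^{(j-l)}g\bigr).
$$
By induction on $j$, we see that $\partial_i^{(j)}I\subseteq I$ for $j<qd_i$.

\medskip

Let $\mu(f)$ be the coefficient of $\prod_{i\le s}X_i^{(q-1)d_i}$ in $f$. This
is the constant term of $\prod_{i\le s}\partial_i^{((q-1)d_i)}f$, and so
$\mu(I)=0$. But $\mu(h_q)=1$. Hence $h_q\notin I$, which forces
$\sigma\le n+\delta$.

\medskip

Suppose that $\sigma=n+\delta$. In degree $(q-1)\sigma$ the ideal $I$ is the
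hyperplane $\ker\lambda$. It lies in the hyperplane $\ker\mu$, so the two
coincide. Since $\mu(\p)=0$, we get $\lambda(\p)=0$, and this holds for every
admissible $q$. If $G\ne1$ there is a nonzero form $c\in\p$, and for large $q$
there is $r\in R$ with $\kappa(rc)=1$. Given a retraction $\rho:R\to A$, the map
$f\mapsto\rho(\kappa(rf))$ would be a $q^{-1}$--linear map of $A$ sending $c$ to
$1$. By Lemma \ref{L:cartier} this contradicts $\lambda(cA)=0$. So $A$ is not
F--regular.
\end{proof}

For the converse we work over $K=\F_q$, so that $V$ is a finite set. For
$f\in R$ put
$$
S(f)=\sum_{a\in V}f(X+a).
$$

\begin{lem}\label{L:sum}
Let $K=\F_q$ and let $f\in R$ be a form of degree $d$. Suppose that $S(f)\ne0$,
and that its nonzero component $f_0$ of least degree has degree $r$. Then
$d\ge n(q-1)+qr$, and if equality holds then $\kappa(f)=(-1)^{n+r}f_0$.

Moreover, every form $f$ of degree $n(q-1)$ satisfies
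$\kappa(f)=(-1)^n\sum_{a\in V}f(a)$.
\end{lem}

\begin{proof}
Let $T_i=X_i^q-X_i$. Dividing repeatedly by these polynomials, we may write
$$
f=\sum_{0\le\alpha_i<q}g_\alpha(T_1,\dots,T_n)X^\alpha,\qquad
q\deg g_\alpha+|\alpha|\le d .
$$
Let $g$ be the coefficient with $\alpha=(q-1,\dots,q-1)$. Then
$\deg g\le(d-n(q-1))/q$, and comparing terms of degree $d$ shows that
$\kappa(f)$ is the component of $g(X)$ of degree $(d-n(q-1))/q$.

\medskip

The $T_i$ are unchanged by translations by elements of $V$. The sum
$\sum_{a\in\F_q}(X_i+a)^j$ is $0$ for $0\le j<q-1$, and is $-1$ for $j=q-1$.
Therefore $S(f)=(-1)^ng(T_1,\dots,T_n)$. The lowest term of $T_i$ is $-X_i$, so
the lowest component of $g(X)$ is $(-1)^{n+r}f_0$. This proves the first two
assertions. If $d=n(q-1)$ then $g$ is the constant $\kappa(f)$, and we get the
last assertion by setting $X=0$.
\end{proof}

\begin{lem}\label{L:key}
Let $K=\F_q$. Suppose there is no $a\in V\setminus Z$ for which $A$ is a direct
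summand of $R^{G_a}$. Then $\sigma\ge n+\delta$. If equality holds then
$\Phi(h_q)=\pm1$, and $A$ is F--pure.
\end{lem}

\begin{proof}
For $a\in V$ consider the rational function
$$
u_a=\frac{h_q(X+a)\,\theta(X+a)}{\theta(X)} .
$$
Since $h_q\theta$ and $\theta$ are semi-invariants with the same character, we
have $g\cdot u_a=u_{ga}$ for $g\in G$. Hence
$$
S(h_q\theta)=\theta\sum_{a}\Tr_{G_a}^G(u_a),
$$
where $a$ runs over representatives of the orbits of $G$ on $V$.

\medskip

Let $H=G_a$. As $a\in V^H$, we have $\theta_H(X+a)=\theta_H(X)$, and so
$$
u_a\,\theta/\theta_H=(h_q\theta/\theta_H)(X+a)\in R .
$$
By \eqref{E:trace}, $x\mapsto\Tr_H^G(u_ax)$ is an $A$--linear map $R^H\to A$.
Thus $\Tr_H^G(u_a)\in J(A,R^H)$. If $a\notin Z$, this homogeneous ideal is
proper by hypothesis, so the contribution of the orbit lies in $\m$. If
$a\in Z$, the contribution is $h_q(X+a)$. It follows that
$S(h_q\theta)=\theta w$, where $w\in A$ has constant term
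$$
\sum_{a\in Z}h_q(a)=\prod_{i=1}^s\ \sum_{a_i\in\F_q}a_i^{(q-1)d_i}=(-1)^s .
$$

So the lowest component of $S(h_q\theta)$ is $(-1)^s\theta$. Lemma \ref{L:sum}
now gives
$$
(q-1)\sigma+\delta\ \ge\ n(q-1)+q\delta ,
$$
that is, $\sigma\ge n+\delta$. In the case of equality it gives
$\kappa(h_q\theta)=\pm\theta$, and $A$ is F--pure by Lemma \ref{L:cartier}.
\end{proof}

\begin{thm}\label{T:main}
Let $V$ be a vector space of dimension $n$ over a perfect field $K$ of
characteristic $p>0$, let $R=K[V]$, and let $G$ be any finite subgroup of $GL(V)$.
\begin{enumerate}
\item $R^G$ is F--pure if and only if $\sigma(H)\le n+\delta(H)$ for every
isotropy subgroup $H$ of $G$.
\item $R^G$ is F--regular if and only if $\sigma(H)<n+\delta(H)$ for every
isotropy subgroup $H\ne1$ of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
The conditions are necessary by Lemmas \ref{L:isotropy} and \ref{L:necessary}.
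To see that they are sufficient we may take $K=\F_q$, by Lemma \ref{L:special}.
We use induction on $|G|$, the case $G=1$ being clear. Note that $G$ is itself
an isotropy subgroup. For $a\in V\setminus Z$ the subgroup $G_a$ is proper, and
its isotropy subgroups are isotropy subgroups of $G$.

\medskip

Assume the inequalities in (1). By induction $R^{G_a}$ is F--pure for each
$a\notin Z$. If $R^G$ is a direct summand of one of these rings, it is F--pure.
Otherwise Lemma \ref{L:key} gives $\sigma\ge n+\delta$. Equality then holds, and
the same lemma shows that $R^G$ is F--pure.

\medskip

Assume the inequalities in (2). Since $\sigma<n+\delta$, Lemma \ref{L:key} shows
that $R^G$ is a direct summand of $R^{G_a}$ for some $a\notin Z$. By induction
$R^{G_a}$ is a direct summand of $R$, and hence so is $R^G$.
\end{proof}

\begin{rem}
Let $K$ be algebraically closed. Applying the theorem to each $G_a$ and using
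Lemma \ref{L:isotropy}, we see that the non F--pure locus of $R^G$ is the union
of the images of the spaces $V^H$, over the isotropy subgroups with
$\sigma(H)>n+\delta(H)$. The non F--regular locus is the corresponding union
over the $H\ne1$ with $\sigma(H)\ge n+\delta(H)$.
\end{rem}

\begin{cor}\label{C:large}
Let $G\le SL(V)$ and $p>n$. Then $R^G$ is F--pure if and only if it is
F--regular. If $G$ is a $p$--group, this holds if and only if $R^G$ is a
polynomial ring.
\end{cor}

\begin{proof}
If $R^G$ is F--pure but not F--regular, some isotropy subgroup $H\ne1$ has
$\sigma(H)=n+\delta(H)$. Then $0<\dim V^H<n$. As $\sigma(H)$ is a sum of
$\dim V^H$ powers of $p$, \eqref{E:cong} shows that $p-1$ divides $n-\dim V^H$.
So $p\le n$. The last assertion follows from \cite[Theorem 1.3]{Chen}.
\end{proof}

The cyclic group permuting $p$ variables shows, for $p$ odd, that the bound
$p>n$ is sharp. In the absence of pseudo-reflections, the sum over rational
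points yields the module structure of $V$ as well.

\begin{thm}\label{T:small}
Suppose that $G$ contains no pseudo-reflections. Then $R^G$ is F--pure if and
only if a Sylow $p$--subgroup $P$ of $G$ permutes a basis of $V$.
\end{thm}

\begin{proof}
If $P$ permutes a basis then $R^P$ is F--pure, by \cite{Gl} or Example
\ref{X:perm}, and $R^G$ is a direct summand of it. Conversely let $R^G$ be
F--pure. By Lemma \ref{L:special} we may take $K=\F_q$. Since $\theta=1$, there
is an invariant form $h$ of degree $n(q-1)$ with $\kappa(h)=1$. Write
$\partial_i=\partial_i^{(1)}$. For a linear form $w$, \eqref{E:hasse} and Lemma
\ref{L:sum} give
$$
0=\kappa(\partial_i(wh))=\partial_iw+(-1)^n\sum_{a\in V}w(a)\,(\partial_ih)(a).
$$
Setting $dh_a=\sum_i(\partial_ih)(a)X_i$, we get
$w=(-1)^{n+1}\sum_{a}w(a)\,dh_a$. As $h$ is invariant, the map $a\mapsto dh_a$
is equivariant. So the identity map of $V^*$ factors through the permutation
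module of all functions $V\to K$, and $V^*$ is a direct summand of that module.
The transitive permutation modules of $P$ have one--dimensional socles, and so
are indecomposable. By the Krull--Schmidt theorem $V^*$ is a permutation module
for $P$, and hence so is $V$.
\end{proof}

\section{Permutation groups, symplectic groups, and six points in the plane}

\begin{ex}\label{X:perm}
Let $H$ permute the variables. For an orbit $O$, let $|O|_p$ be the largest
power of $p$ dividing $|O|$, and let $Y_O$ be the common restriction to $V^H$ of
the variables in $O$. The elementary symmetric function of degree $|O|_p$ in
these variables restricts to a nonzero multiple of $Y_O^{|O|_p}$. On the other
hand, if the orbit sum of a monomial has nonzero restriction, the monomial is
fixed by a Sylow $p$--subgroup. The orbits of that subgroup on $O$ have length
divisible by $|O|_p$. Therefore
$$
\sigma(H)=\sum_O|O|_p\le n .
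$$
Theorem \ref{T:main} recovers the F--purity of permutation invariants. It also
shows that they fail to be F--regular exactly when some nontrivial isotropy
subgroup contains no transposition and has all its orbits of $p$--power length.
For $p$ odd and $p\le n$, the subgroup $A_p$ of $A_n$ is of this kind, which is
the theorem on alternating groups in \cite{Singh}.
\end{ex}

\begin{ex}
Let $G=Sp_{2m}(\F_q)$ with $m\ge2$, and let $H$ be the pointwise stabilizer of
the orthogonal complement of a totally isotropic plane in $\F_q^{2m}$. We may
discard $2m-4$ fixed variables, which contribute equally to $n$ and to
$\sigma(H)$. Then $H$ fixes $X=(X_1,X_2)$ and acts on $Y=(Y_1,Y_2)$ by
$Y\mapsto Y+MX$, where $M$ runs over the symmetric matrices over $\F_q$. There
are $q+1$ reflecting hyperplanes, each contributing $q-1$ to $\delta(H)$, so
$\delta(H)=q^2-1$.

\medskip

Suppose that an invariant form $N$ restricts on $X=0$ to $\ell(Y)^d$, where
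$\ell\neq0$ is linear and $d>0$. Give $X$ a value $x$ whose coordinates are
algebraically independent over $K$. The $q^3$ points $Y=Mx$ lie on both of the
plane curves
$$
N(x,Y)=N(x,0),\qquad x_1Y_1^q+x_2Y_2^q=x_1^qY_1+x_2^qY_2 .
$$
These have no common point at infinity, so B\'ezout's theorem gives
$dq\ge q^3$. Hence
$$
\sigma(H)\ge2q^2>q^2+3=4+\delta(H),
$$
and $R^G$ is not F--pure, for any $m\ge2$ and any $q$.
\end{ex}

\begin{ex}\label{X:six}
Let $p=2$. Let $\ell_1,\dots,\ell_6$ be linear forms on $K^3$ which, as points
of a projective plane, do not lie on a conic and have no three collinear. Let
$Z$ be the cokernel of $(\ell_1,\dots,\ell_6):K^3\to K^6$, and let
$z_1,\dots,z_6\in Z$ be the images of the standard basis vectors. Their linear
relations are $\sum_e\ell_e(x)z_e=0$ for $x\in K^3$, and any three of them are
independent. Let $G$ be generated by the commuting transvections
$$
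g_e(x,z)=(x,\ z+\ell_e(x)z_e)
$$
of $V=K^3\oplus Z$. Since $g_1\dotsm g_6=1$, each element of $G$ is a product of
at most three distinct $g_e$. Such a product fixes $(x,z)$ only if each of its
factors does. Thus $|G|=32$, $V^G=Z$ and $\delta(G)=6$. Every proper isotropy
subgroup is generated by at most two of the $g_e$, which are disjoint
transpositions in a suitable basis, and so has polynomial invariants.

\medskip

We claim that $\sigma(G)\le12$. Let $Y_1,Y_2,Y_3$ be a basis of $Z^*$, and let
$Y\in Z^*$. It suffices to find an invariant
$Y^4+\sum_ib_i(x)Y_i^2+\sum_ic_i(x)Y_i$, where the $b_i$ are quadrics and the
$c_i$ are cubics. Invariance under $g_e$ means that
$$
\sum_ic_iY_i(z_e)=Y(z_e)^4\ell_e^3+\ell_e\sum_ib_iY_i(z_e)^2 .
$$
These six equations can be solved for the $c_i$ if their right hand sides
satisfy the relations among the $z_e$. This amounts to
\begin{equation}\label{E:six}
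\sum_eY(z_e)^4\ell_e(x)^3\ell_e(x')=\sum_ib_i(x)B_i(x,x'),
\end{equation}
where $B_i(x,x')=\sum_eY_i(z_e)^2\ell_e(x)\ell_e(x')$. The bilinear forms $B_i$
are alternating, since $B_i(x,x)=Y_i(\sum_e\ell_e(x)z_e)^2=0$. They are linearly
independent, since the tensors $\ell_e\otimes\ell_e$ are independent when the
points are not on a conic. So they span all alternating forms on $K^3$. The left
side of \eqref{E:six} is linear in $x'$ and vanishes for $x'=x$. By exactness of
the Koszul complex on $x_1,x_2,x_3$, the required $b_i$ exist.

\medskip

Since $n+\delta(G)=12$, the ring $R^G$ is F--pure. If it were a polynomial ring,
three of its generators would be linear, and the degrees of the other three
would have product $32$ and sum $9$, which is impossible. By
\cite[Theorem 1.3]{Chen} it is not F--regular. Note that every isotropy subgroup
of $G$ is generated by transvections, and that the reflecting hyperplanes
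recover the six points, which have four moduli.
\end{ex}

\section{Rings of invariants of $p$--groups}

Let $K$ be algebraically closed, let $P\ne1$ be a finite $p$--subgroup of
$GL(V)$, and put $A=R^P$ and $Z=V^P$. As before, $s=\dim Z$ and $\p$ is the
kernel of $A\to K[Z]$. With $c=n-s$, choose $P$--stable subspaces
$$
V=V_0\supset V_1\supset\dots\supset V_c=Z,
$$
each a hyperplane in the one before. Let $H_j$ be the pointwise stabilizer of
$V_j$, a normal subgroup of $P$. Let $A_j$ and $C_j$ be the images of $A$ and of
$R^{H_j}$ in $K[V_j]$, and let $B_j=C_j^P$. The first lemma, and the plan of
descending along the flag, are adapted from the proof of
\cite[Theorem 1.3]{Chen}.

\begin{lem}\label{L:flag}
The ring $B_j$ is the normalization of $A_j$. For $j<c$, the kernel of the
restriction $B_j\to K[V_{j+1}]$ is generated by a form $u_j$ of $p$--power
degree. The ring $B_{c-1}$ is a polynomial ring on $s+1$ forms of $p$--power
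degree.
\end{lem}

\begin{proof}
By Lemma \ref{L:additive}, $C_j$ is a polynomial ring which contains the $q$th
powers of all elements of $K[V_j]$, for some $q$. So $B_j$ is normal, and
$P/H_j$ acts faithfully on $C_j$. The image of the trace $C_j\to B_j$ is then a
nonzero ideal of $B_j$, and it lies in $A_j$ because traces can be lifted to
$R^{H_j}$. Hence the finite extension $A_j\subseteq B_j$ is birational.

\medskip

Let $\ell$ be a linear form on $V_j$ defining $V_{j+1}$. It is fixed by $P$. The
height one prime $\ell K[V_j]\cap C_j$ is principal, and is the only minimal
prime of $\ell^qC_j$. So it is generated by $u_j=\ell^d$ for some $d$ dividing
$q$. This invariant also generates the contraction to $B_j$. Finally, Lemma
\ref{L:additive} applies to the subalgebra $B_{c-1}/(u_{c-1})$ of $K[Z]$.
Lifting its generators gives the last assertion.
\end{proof}

\begin{lem}\label{L:conductor}
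Suppose that $A$ is Cohen--Macaulay and F--pure, and is regular at all primes
not containing $\p$. Then for $j\le c-1$ the kernel of $A\to A_j$ is generated
by $j$ forms of $p$--power degree, and $\p B_j\subseteq A_j$.
\end{lem}

\begin{proof}
The ideal $J(A,R)$ is radical. Indeed, if $y^p=\rho(1)$ and $\phi$ is a
$p^{-1}$--linear map of $A$ with $\phi(1)=1$, then $f\mapsto\phi(\rho(f^p))$ is
an $A$--linear map $R\to A$ sending $1$ to $y$. Since $R$ is flat over the
regular locus of $A$, it follows that $\p\subseteq J(A,R)$.

\medskip

We use induction on $j$. Suppose that the kernel $\mathfrak a$ of $A\to A_j$ is
generated by $j$ forms of $p$--power degree, as is the case for $j=0$. The zero
set of $\mathfrak a$ in $V$ is $V_j$, so the kernel of $R^{H_j}\to C_j$ is the
only minimal prime of $\mathfrak aR^{H_j}$. The extension $A\subseteq R^{H_j}$
is unramified at this prime, as $H_j$ is the inertia group of $V_j$. Also
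$\mathfrak aR^{H_j}$ is unmixed, as $R^{H_j}$ is Cohen--Macaulay by Lemma
\ref{L:isotropy}. Therefore $C_j=R^{H_j}/\mathfrak aR^{H_j}$.

\medskip

Let $y\in\p$, and choose an $A$--linear map $R^{H_j}\to A$ sending $1$ to $y$.
Reducing modulo $\mathfrak a$ gives an $A_j$--linear map $C_j\to A_j$. On the
birational extension $B_j$ of $A_j$, this map must be multiplication by $y$. So
$\p B_j\subseteq A_j$.

\medskip

If $j\le c-2$, then $\p A_j$ has height at least two in the Cohen--Macaulay
domain $A_j$, and so $B_j=A_j$. We may then lift $u_j$ to a form in $A$, and
this together with $\mathfrak a$ generates the kernel of $A\to A_{j+1}$.
\end{proof}

\begin{thm}\label{T:pgroup}
Let $K$ have characteristic $p\ge5$, and let $P$ be a finite $p$--subgroup of
$GL(V)$. Then $R^P$ is a polynomial ring if and only if it is Cohen--Macaulay
and F--pure.
\end{thm}

\begin{proof}
Only one direction needs proof, and we may assume that $K$ is algebraically
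closed and $P\ne1$. By Lemma \ref{L:isotropy} and induction on $|P|$, the
hypotheses of Lemma \ref{L:conductor} hold. The character $\chi$ is trivial, so
the proof of Lemma \ref{L:cartier} shows that $\omega$ generates the canonical
module of $A$. Thus $A$ is Gorenstein, with $a$--invariant $-n-\delta(P)$.

\medskip

Put $A'=A_{c-1}$, $B=B_{c-1}$ and $u=u_{c-1}$. The ring $A'$ is the quotient of
$A$ by a regular sequence of $c-1$ forms of $p$--power degree. So it is
Gorenstein, and by \eqref{E:cong} and Lemma \ref{L:flag},
\begin{equation}\label{E:ainv}
a(A')\equiv-n+c-1=-(s+1)\equiv a(B)\pmod{p-1}.
\end{equation}
If $A'=B$ then $A$ is generated by $(c-1)+(s+1)=n$ elements, and we are done.

\medskip

Suppose that $A'\ne B$. The conductor $\mathfrak c=\Hom_{A'}(B,A')$ is a
canonical module for $B$, and so is a proper principal ideal of $B$, generated
in degree $a(A')-a(B)$. It has height one and contains the height one prime
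$\p A'$, by Lemma \ref{L:conductor}. Hence $\mathfrak c=\p A'$, and
$\mathfrak c=u^mB$ for some $m$. Over the one--dimensional Gorenstein ring
$A'_\p$, the modules $(B/A')_\p$ and $(A'/\mathfrak c)_\p$ have the same length,
which is one. So $(B/u^mB)_\p$ has length two. That length is $m$ times the
degree of $B/uB$ over $A/\p$, and this degree is a power of $p$ by Lemma
\ref{L:additive}. As $p$ is odd, $m=2$. Now \eqref{E:ainv} gives
$$
0\equiv a(A')-a(B)=2\deg u\equiv2\pmod{p-1},
$$
which is impossible for $p\ge5$.
\end{proof}

\begin{rem}
The invariants of $A_3$ in characteristic three, and those of the group
generated by the permutation $(12)(34)$ in characteristic two, are
hypersurfaces. By Example \ref{X:perm} they are F--pure and not F--regular, so
the condition $p\ge5$ is needed. The cyclic group permuting $p$ variables shows
that the Cohen--Macaulay hypothesis is needed as well.
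\end{rem}

\end{document}
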